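\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tp}{\widetilde{\mathbb{P}}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\bt}{\bar\tau}
\newcommand{\bx}{\bar x}
\newcommand{\bPhi}{\overline{\Phi}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks[3]

\begin{document}

\begin{center}
{\Large\bf Exact large deviations and moments for intermittent maps\\[1mm] and the infinite-horizon Lorentz gas}
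\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{center}{\bf Abstract}\end{center}

We find an asymptotic equivalent for the tail of Birkhoff sums of intermittent maps, uniformly from the scale of the limit law up to the linear scale. It is the sum of a Gaussian term and of an explicit polynomial term, produced by one long laminar phase. The maps need not be Markov, and the observables have bounded variation or a power singularity at the neutral point. For bounded observables we deduce equivalents for the moments. These results follow from a theorem on processes made of heavy-tailed, exponentially mixing excursions, which also covers the planar periodic Lorentz gas with infinite horizon. There we express the tail of the displacement through the widths of the corridors, we prove that the mean square displacement is twice the value suggested by the central limit theorem, and we show that the moment of order $m>2$ grows like an explicit multiple of $t^{m-1}$.

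\section{Introduction}

For centered i.i.d.\ variables $X_i$ with variance $\sigma^2$ and regularly varying tails of index $p>2$, a theorem of A.~V.~Nagaev (see \cite{Na,Roz}) describes the tail of the sum at every scale: uniformly in $x\ge\sqrt n$,
\begin{equation}\label{nagaev}
\p(X_1+\dots+X_n>x)\sim\bPhi\big(x/(\sigma\sqrt n)\big)+n\,\p(X_1>x),
\end{equation}
where $\bPhi$ is the standard normal tail. The Fuk--Nagaev inequality bounds the left-hand side by two terms of the same nature. It is the inequality, and not the equivalence, that has been carried over to slowly mixing sequences: by Rio \cite{Ri} under strong mixing, and by Dedecker and Merlev\`ede \cite{DM} under $\alpha$-dependence (see also \cite{DGM2,DMR}).

The main application in \cite{DM} concerns interval maps with a neutral fixed point of order $1+\gamma$. For an observable of bounded variation, the probability of a deviation of order $n$ is shown there to be $O(n^{1-1/\gamma})$, and moment bounds are derived. For H\"older observables such estimates go back to Melbourne and Nicol \cite{MN}, Melbourne \cite{M} and Pollicott and Sharp \cite{PS}, and for moments to \cite{MT,GM}. The exponents are known to be optimal. To our knowledge, however, no equivalent of the deviation probability has been obtained, even for a deviation of fixed linear size. Precise large deviations are available for dependent heavy-tailed sequences \cite{MW} and for heavy-tailed observables of Gibbs--Markov maps \cite{IT}. The present situation is different: the summands may be bounded, and the ``big jump'' is a stretch of time whose length can be comparable with $n$.

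The same question arises for the periodic Lorentz gas with infinite horizon. Its central limit theorem, with normalization $\sqrt{t\log t}$, was conjectured by Bleher \cite{Bl} and proved in \cite{SV,CD}, and upper bounds for local large deviations are given in \cite{MPT}. The moments are expected to be anomalous. The moment of order $m>2$ should grow like $t^{m-1}$ \cite{AHO}, and the second moment should be twice that of the limit law (see \cite{De}). This doubling was proved for billiards with cusps by B\'alint, Chernov and Dolgopyat \cite{BCD}. We have not found a proof for the Lorentz gas.

In this paper we prove the analogue of \eqref{nagaev} for both models. For an intermittent map with $\gamma<1/2$ and an observable $f$ of bounded variation with $v=f(0^+)-\nu(f)>0$, we show that
\[
\nu(S_n(f)>x)\sim\bPhi\Big(\frac{x}{\sigma\sqrt n}\Big)+A\Big[n\Big(\frac vx\Big)^{1/\gamma}+\frac{2\gamma-1}{1-\gamma}\Big(\frac vx\Big)^{1/\gamma-1}\Big]
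\]
uniformly for $\sigma\sqrt n\le x\le(v-\varepsilon)n$, with an explicit constant $A$. We treat every $\gamma\in(0,1)$, as well as observables that blow up at $0$. For the Lorentz gas we obtain the tail of the displacement $X_t$ in each direction, and
\[
\E|X_t|^2\sim2A\,t\log t,\qquad \E|X_t|^m\sim\frac m{m-2}\,A\,t^{m-1}\quad(m>2),
\]
where $A$ is now a sum over the corridors.

Polynomial terms of this form were derived for L\'evy walks in the physics literature \cite{RDHB,VBB}. Our proof relies on classical tools: inducing, as in \cite{G}, big and small blocks with Berbee's coupling, Nagaev's truncation, and a non-clustering condition in the spirit of \cite{MW,SV}. The work lies in keeping each error below the probability to be estimated, uniformly in $x$. This must be done although the number of excursions is random and the first excursion is size-biased.

Section \ref{sec:def} sets up the framework and Section \ref{sec:main} states the general results. They are applied to intermittent maps in Section \ref{sec:int} and to the Lorentz gas in Section \ref{sec:lor}. Section \ref{sec:red} contains the two deviation bounds on which everything rests, and Section \ref{sec:proofs} the proofs of the results of Section \ref{sec:main}.

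\section{Definitions and notations}\label{sec:def}

We write $a\ll b$ when $a\le Cb$ for a constant $C$ that does not depend on the running parameters. The letters $c,C$ denote positive constants of this kind, and $\mathcal N$ is a standard normal variable.

\subsection{Excursion processes}

Let $(\omega_j)_{j\in\mathbb Z}$ be a stationary sequence under $\p$. Each \emph{excursion} $\omega_j$ has a duration $\tau_j\ge\tau_*$, where $\tau_*>0$ is a constant, a c\`adl\`ag path $\varphi_j:[0,\tau_j]\to\mathbb R$ with $\varphi_j(0)=0$, and a \emph{size}
\[
M_j\ge\tau_j+\sup_{s,s'}|\varphi_j(s)-\varphi_j(s')| .
\]
Put $V_j=\varphi_j(\tau_j)$ and $\bt=\E\tau_0$. We always assume that $\E M_0<\infty$ and $\E V_0=0$. The excursions are placed end to end: $T_0=0$, $T_{j+1}=T_j+\tau_j$, $\Xi(0)=0$ and $\Xi(T_j+s)=\Xi(T_j)+\varphi_j(s)$ for $0\le s\le\tau_j$.

Let $\zeta$ be uniform on $[0,1]$ and independent of $(\omega_j)$. The process of interest is
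\[
S_t=\Xi(\zeta\tau_0+t)-\Xi(\zeta\tau_0),\qquad\text{under the probability }\ \tp=\frac{\tau_0}{\bt}\,\p .
\]
By Kac's formula, a Birkhoff sum or integral under an ergodic invariant probability has this form, the excursions being the pieces of orbit between visits to a cross-section.

We call $[\zeta\tau_0,\zeta\tau_0+t]$ the \emph{window}. The \emph{overlap} of $\omega_j$ is the length of the intersection of $[T_j,T_{j+1}]$ with the window. Its \emph{contribution} $\Delta_j$ is the increment of $\Xi$ over this intersection. Shifting the $j$th term by $-j$ gives, for $\phi\ge0$,
\begin{equation}\label{campbell}
\tE\sum_{j\in\mathbb Z}\phi(T_j-\zeta\tau_0,\omega_j)=\frac1{\bt}\int_{\mathbb R}\E\,\phi(s,\omega_0)\,ds .
\end{equation}
In particular $\lambda_t(x):=\sum_j\tp(\Delta_j>x)$ depends only on the law of one excursion.

\subsection{Assumptions}

Fix $p>1$ and $\delta\in(0,1]$, and put $q=\min(p,2)$ and $Z_j=(\tau_j,V_j,M_j)$.

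\begin{itemize}
\item[(H1)] $\p(M_0>y)\ll y^{-p}$, and $y^p\,\p(\pm V_0>y)\to\bt a_\pm$ as $y\to\infty$. We set $a=a_++a_-$.
\item[(H2)] $\p(M_0>y,\,M_j>y)\ll y^{-p-\delta}$ for $j\ge1$ and $y\ge1$.
\item[(H3)] Let $I_1,\dots,I_N$ be finite intervals of $\mathbb Z$ at mutual distance at least $g\ge1$, with union $I$. On an enlarged space there are independent blocks $(Z_j^*)_{j\in I_k}$, each distributed as $(Z_j)_{j\in I_k}$, such that
\[
\p\Big(\max_{j\in I}|Z_j-Z_j^*|>Ce^{-cg}\Big)\le C|I|e^{-cg}.
\]
\end{itemize}

\begin{lemma}\label{berbee}
Suppose that $(\xi_j,Z_j)$ is stationary, that $(\xi_j)$ takes countably many values and is $\beta$-mixing with exponential rate, and that for each $m$ there is a function $\chi_m$ with
\[
\p\big(|Z_0-\chi_m(\xi_{-m},\dots,\xi_m)|>Ce^{-cm}\big)\le Ce^{-cm}.
\]
Then {\rm(H3)} holds.
\end{lemma}

\begin{proof}
Enlarge each $I_k$ by $m=\lfloor g/3\rfloor$ on both sides. By Berbee's lemma \cite{Be}, the corresponding blocks of $\xi$ coincide with independent copies $\xi^*$, outside an event of probability $O(Ne^{-cg})$. Draw each block of $Z^*$ from its block of $\xi^*$, independently, using the conditional law of the block of $Z$ given the block of $\xi$. Outside an event of probability $O(|I|e^{-cg})$, both $Z_j$ and $Z_j^*$ are within $Ce^{-cm}$ of the same value of $\chi_m$.
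\end{proof}

\begin{definition}\label{ball}
The excursions are \emph{ballistic}, with velocities $v_1,\dots,v_r$ and weights $A_1,\dots,A_r>0$, if each $\omega_j$ carries a type $\iota_j\in\{1,\dots,r\}$ such that
\[
y^p\,\p(\tau_0>y,\ \iota_0=i)\to\bt A_i ,
\]
and if for each $\varepsilon>0$ there is a constant $C_\varepsilon$ with
\begin{equation}\label{straight}
|\varphi_0(s')-\varphi_0(s)-v_{\iota_0}(s'-s)|\le\varepsilon(s'-s)+C_\varepsilon\qquad(0\le s\le s'\le\tau_0).
\end{equation}
\end{definition}

In the ballistic case we take $M_j=C\tau_j$, and (H1) holds with $a_\pm=\sum_iA_i\max(\pm v_i,0)^p$. We then put
\begin{equation}\label{Psi}
\Psi_t(y)=\Big(\frac t{y^p}+\frac{2-p}{p-1}\,\frac1{y^{p-1}}\Big)\I_{y<t},\qquad
\Lambda_t(x)=\sum_{i:\,v_i>0}A_i\Psi_t(x/v_i).
\end{equation}
Note that $\Psi_t(y)$ is of exact order $ty^{-p}$ for $0<y<t$.

\subsection{The Gaussian term}

Suppose that $a>0$, and define
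\begin{equation}\label{Bt}
B_t=\begin{cases}
\sigma^2t,\quad\text{where }\sigma^2=\bt^{-1}\sum_{k\in\mathbb Z}\Cov(V_0,V_k),&\text{if }p>2,\\
(t/\bt)\,\E\min(V_0^2,t)\ \sim\ a\,t\log t&\text{if }p=2,\\
0&\text{if }p<2 .
\end{cases}
\end{equation}
We show in Section \ref{sec:prep} that the series converges and that $\sigma>0$. Put
\[
G_t(x)=\bPhi\big(x/\sqrt{B_t}\big)\quad(\text{and }G_t=0\text{ if }p<2),\qquad \bx=\max\big(x,\sqrt{B_t}\big).
\]
Finally, fix a constant $K$ and a function $w_t\to\infty$. We call $x$ \emph{admissible} if $0\le x\le Kt$ when $p\ge2$, and if $w_tt^{1/p}\le x\le Kt$ when $p<2$.

\section{Main results for excursion processes}\label{sec:main}

Throughout this section (H1)--(H3) hold, $a>0$ unless we say otherwise, and $t\to\infty$.

\subsection{Large deviations}

\begin{theorem}\label{thm:gen}
\begin{enumerate}
\item There is $\eta_0>0$ such that, uniformly over admissible $x\le t^{1/q+\eta_0}$,
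\[
\tp(S_t>x)=(1+o(1))\,G_t(x)+(a_++o(1))\,t\,\bx^{-p}.
\]
\item For any $\eta>0$ and $\varepsilon\in(0,1)$, uniformly for $t^{1/q+\eta}\le x\le Kt$,
\[
\lambda_t((1+\varepsilon)x)-o(tx^{-p})\le\tp(S_t>x)\le\lambda_t((1-\varepsilon)x)+o(tx^{-p}).
\]
\end{enumerate}
\end{theorem}

For ballistic excursions the two ranges merge into a single formula, and we can say how a deviation occurs. Let $L_t$ be the largest overlap and $\iota(t)$ the type of the first excursion that achieves it.

\begin{theorem}\label{thm:ball}
Assume that the excursions are ballistic, and let $\varepsilon,\eta>0$.
\begin{enumerate}
\item Uniformly over the admissible $x$ such that $|x-v_it|\ge\varepsilon t$ whenever $v_i>0$,
\[
\tp(S_t>x)=(1+o(1))\,G_t(x)+\Lambda_t(\bx)+o(t\,\bx^{-p}).
\]
\item Here $a=0$ is allowed. Uniformly for $t^{1/q+\eta}\le x\le Kt$,
\begin{gather}
\tp(L_t>x,\ \iota(t)=i)=A_i\Psi_t(x)+o(tx^{-p}),\label{lawL}\\
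\tp\Big(|S_t-v_{\iota(t)}L_t|+\Big|\sup_{s\le t}S_s-\max(v_{\iota(t)},0)L_t\Big|>\varepsilon x\Big)=o(tx^{-p}).\label{closeL}
\end{gather}
\end{enumerate}
\end{theorem}

\begin{remark}
If $a_+>0$, the polynomial term overtakes the Gaussian one at $x^2\sim(p-2)\sigma^2t\log t$ when $p>2$, and at $x^2\sim2B_t\log\log t$ when $p=2$. The points $v_it$ have to be excluded because $\Psi_t$ jumps at $y=t$. The jump accounts for windows that lie inside a single excursion. For $x\ge\varepsilon t+\max(\max_iv_it,0)$, the theorem only gives the upper bound $o(t^{1-p})$.
\end{remark}

\subsection{Moments}

\begin{theorem}\label{thm:mom}
Assume that the excursions are ballistic, and let $m>0$.
\begin{enumerate}
\item If $m>p$, then
\[
\tE|S_t|^m\sim B_t^{m/2}\,\E|\mathcal N|^m+\frac{m(m-1)}{(p-1)(m-p)(m+1-p)}\Big(\sum_iA_i|v_i|^m\Big)t^{m+1-p}.
\]
\item If $p>2$ and $m\le p$, or if $p=2$ and $m<2$, then $\tE|S_t|^m\sim B_t^{m/2}\,\E|\mathcal N|^m$.
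\item If $p=2$, then $\tE S_t^2\sim2B_t\sim2a\,t\log t$. If $p<2$, then $\tE|S_t|^p\sim(p-1)\,a\,t\log t$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $p>2$, the moments of $S_t/\sqrt t$ converge to the Gaussian ones exactly when $m<2p-2$. At $m=2p-2$ the two terms of Item 1 have the same order, so the moment converges to a strictly larger limit.
\end{remark}

\section{Application to intermittent maps}\label{sec:int}

\subsection{Statements}

We use the class of maps introduced in \cite{DGM}.

\begin{definition}
A topologically transitive map $\theta$ of $[0,1]$ is a \emph{GPM map} with parameter $\gamma\in(0,1)$ if $[0,1]$ is cut into finitely many intervals, on the closure of each of which $\theta$ has a $C^1$ extension, in such a way that:
\begin{enumerate}
\item on each interval except the first one, $[0,y_1]$, the extension is $C^2$ and $|\theta'|>1$;
\item on $(0,y_1]$ it is $C^2$ with $\theta'>1$, and $\theta(0)=0$, $\theta'(0)=1$, $\theta''(x)\sim\kappa\gamma(1+\gamma)x^{\gamma-1}$ as $x\to0$, for some $\kappa>0$.
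\end{enumerate}
\end{definition}

Thus $\theta(x)-x\sim\kappa x^{1+\gamma}$. Let $\nu$ be the absolutely continuous invariant probability, $h$ its density, and $S_n(f)=\sum_{k=0}^{n-1}(f\circ\theta^k-\nu(f))$. The map enters our formulas through the constants
\begin{equation}\label{JA}
J=\lim_{z\to0}z^{-1}\,\nu\big(\{x>y_1:\theta(x)\le z\}\big)\in(0,\infty),\qquad A=J\,(\gamma\kappa)^{-1/\gamma}.
\end{equation}
For the map of Liverani, Saussol and Vaienti \cite{LSV}, $J=h(1/2)/2$ and $A=h(1/2)\gamma^{-1/\gamma}/4$.

Below, $B_n$ is given by \eqref{Bt} for the excursions defined in Section \ref{sec:intproof}. When $p>2$ we have $B_n=\sigma^2n$, where $\sigma^2>0$ is the variance in the central limit theorem. We put $x_n=\sqrt{B_n}$ if $p\ge2$ and $x_n=w_nn^{1/p}$ if $p<2$.

\begin{theorem}\label{thm:bv}
Let $f$ have bounded variation, with $v=f(0^+)-\nu(f)>0$, and let $p=1/\gamma$. For any $\varepsilon>0$, uniformly for $x_n\le x\le(v-\varepsilon)n$,
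\[
\nu(S_n(f)>x)\sim G_n(x)+A\Psi_n(x/v).
\]
For any fixed $y\in(0,v)$,
\begin{equation}\label{lin}
\lim_{n\to\infty}n^{\frac{1-\gamma}\gamma}\,\nu\Big(\max_{k\le n}|S_k(f)|>ny\Big)=A\Big[\Big(\frac vy\Big)^{1/\gamma}+\frac{2\gamma-1}{1-\gamma}\Big(\frac vy\Big)^{1/\gamma-1}\Big].
\end{equation}
The moments of $S_n(f)$ are given by Theorem \ref{thm:mom}, with $r=1$, $v_1=v$, $A_1=A$ and $a=Av^p$.
\end{theorem}

\begin{theorem}\label{thm:sing}
Let $f(x)\sim C_0x^{-s}$ as $x\to0$, with $C_0>0$ and $0<s<1-\gamma$. Assume that the variation of $f$ on $[z,1]$ is bounded by a power of $1/z$ for small $z$, as is the case when $f$ is monotonic. Let $p=1/(\gamma+s)$. Then, uniformly for $x_n\le x\le Kn$,
\[
\nu(S_n(f)>x)\sim G_n(x)+J\Big(\frac{C_0\,p}{\kappa}\Big)^p\frac n{x^p}.
\]
\end{theorem}

\begin{remark}
The exponent $p=1/(\gamma+s)$ is the one in the upper bounds of \cite[Section 4.3]{DM}, and \eqref{lin} is the limit of the quantity bounded there. For $p<2$, the range $x=O(n^{1/p})$ that we leave out is the range of the stable limit law (see \cite{G}).
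\end{remark}

The next result describes the large deviations of the empirical measure $\mathcal E_n=n^{-1}\sum_{k<n}\delta_{\theta^kx}$. At the leading order they are carried by the segment from $\nu$ to $\delta_0$.

\begin{corollary}\label{cor:emp}
Let $p=1/\gamma$. Let $\Gamma$ be a weakly continuous function on the probability measures on $[0,1]$ that vanishes near $\nu$. Then
\[
n^{p-1}\int\Gamma(\mathcal E_n)\,d\nu\to A\int_0^1\Gamma\big(y\delta_0+(1-y)\nu\big)\Big(\frac p{y^{p+1}}+\frac{2-p}{y^p}\Big)dy+\frac{A}{p-1}\,\Gamma(\delta_0).
\]
\end{corollary}

\subsection{Verification of the assumptions}\label{sec:intproof}

Let $\psi_0$ be the inverse of the first branch. Take $z_0$ so small that $\psi_0$ is concave on $[0,z_0]$ and that the image of every other branch either contains $(0,z_0]$ or misses it. Put $z_n=\psi_0^n(z_0)$, so that $z_n\sim(\gamma\kappa n)^{-1/\gamma}$. Let $R$ be the first return time to $Y=(z_1,1]$, and let $F=\theta^R$. We use two known facts.

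\begin{itemize}
\item[(I1)] (\cite{Z}, \cite[Section 3]{DGM}.) The map $F$ is uniformly expanding and belongs to Rychlik's class. It preserves $\nu|_Y$ and is ergodic. On $Y$, the density $h$ has bounded variation and is bounded away from $0$.
\item[(I2)] (Rychlik \cite{Ry}.) For such a map there is a partition $Y_0,\dots,Y_{d-1}$ of $Y$, cyclically permuted by $F$, with the following property. Under $\nu(\cdot\,|Y_0)$, the labels $\xi_j$ of the branches of $F^d$ containing $F^{dj}x$ form a $\beta$-mixing sequence with exponential rate.
\end{itemize}

By (I1) the limit $J$ exists. It is positive because, by transitivity, some branch other than the first one reaches $0$. For $x\in Y$ and $n\ge1$, we have $R(x)>n$ if and only if $\theta(x)\le z_n$. Hence
\begin{equation}\label{tailR}
\nu(Y\cap\{R>n\})\sim Jz_n\sim An^{-1/\gamma}.
\end{equation}
The inverse branches of $F$ with $R=k+1\ge2$ are defined on $(z_1,z_0]$. They are compositions of $\psi_0^k$ with one of finitely many contractions. By concavity, their derivatives are at most $(z_{k+1}-z_{k+2})/(z_1-z_2)$ in absolute value. Summing over $k\ge n$ and using (I1), we get $\nu(Y\cap\{R>n\}\cap F^{-1}E)\ll z_n\nu(E)$ for all measurable $E\subset Y$. Therefore
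\begin{equation}\label{twoR}
\nu(Y\cap\{R>n,\ R\circ F^j>n\})\ll n^{-2/\gamma}\qquad(j\ge1).
\end{equation}

We take as excursions the pieces of orbit between visits to $Y_0$, under $\p=\nu(\cdot\,|Y_0)$, and we extend the sequence to $j\in\mathbb Z$ by stationarity. Thus
\[
\tau_0=\sum_{i<d}R\circ F^i,\qquad\varphi_0(u)=S_{\lfloor u\rfloor}(f),\qquad\bt=1/\nu(Y_0).
\]
By Kac's formula, $\E V_0=0$ and $(S_n)$ under $\tp$ has the law of $(S_n(f))$ under $\nu$. By \eqref{twoR}, the event that two of the $d$ returns are large does not contribute to the tail of $\tau_0$. So \eqref{tailR} gives
\[
\p(\tau_0>y)/\bt\sim\sum_{i<d}\nu(Y_i\cap\{R>y\})\sim Ay^{-1/\gamma}.
\]
Set $M_j=C\tau_j^{1+s/\gamma}$, with $s=0$ when $f$ has bounded variation. For large $C$ this is a valid size, and $\p(M_0>y)\ll y^{-p}$ with $p=1/(\gamma+s)$. Assumption (H2) follows from \eqref{twoR}.

We check (H3) with Lemma \ref{berbee}. The variables $\tau_0$ and $M_0$ are functions of $\xi_0$. There are $O(T^d)$ branches with $\tau_0\le T$. On each of them the iterates $\theta^l$, $l<\tau_0$, are monotonic and take values in $[z_{T+1},1]$. So the variations of $V_0$ on these branches add up to $O(T^C)$. The cylinders determined by $(\xi_0,\dots,\xi_m)$ have measure $O(e^{-cm})$. Replacing $V_0$ by one of its values on each cylinder therefore causes an error $O(T^Ce^{-cm})$ in $\mathbb L^1(\{\tau_0\le T\})$. It remains to take $T=e^{\varepsilon m}$ with $\varepsilon$ small and to apply Markov's inequality.

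\begin{proof}[Proof of Theorem \ref{thm:bv}]
An excursion spends a bounded time outside any given neighborhood of $0$, and $f(x)\to f(0^+)$ as $x\to0$. Hence \eqref{straight} holds with the single velocity $v$. We apply Theorems \ref{thm:ball} and \ref{thm:mom}. For \eqref{lin}, we use \eqref{lawL} together with \eqref{closeL} for $f$ and $-f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
The sum of $f-\nu(f)$ along a return of length $R\to\infty$ is equivalent to
\[
C_0\sum_{k\le R}(\gamma\kappa k)^{s/\gamma}\sim DR^{1+s/\gamma},\qquad D=C_0\gamma p\,(\gamma\kappa)^{s/\gamma}.
\]
By \eqref{tailR} and \eqref{twoR}, (H1) holds with $a_-=0$ and $a_+=AD^p=J(C_0p/\kappa)^p$. By \eqref{campbell}, the excursions contained in the window contribute $\E[(t-\tau_0)_+\I_{V_0>x}]/\bt$ to $\lambda_t(x)$, and the others at most $2\E[\tau_0\I_{M_0>x}]/\bt$. Now $\E[\tau_0\I_{M_0>x}]\ll x^{\gamma p-p}$ and $\gamma p<1$. So $\lambda_t(x)\sim a_+tx^{-p}$ when $x\to\infty$ and $x=O(t)$. Theorem \ref{thm:gen} gives the result.
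\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:emp}]
The variable $L_n$ does not depend on the observable. Apply \eqref{closeL}, with $x=n$, to finitely many Lipschitz functions. Outside an event of probability $o(n^{1-p})$, the measure $\mathcal E_n$ is then as close as we wish to $(L_n/n)\delta_0+(1-L_n/n)\nu$. By \eqref{lawL}, $n^{p-1}\tp(L_n/n>y)\to A\Psi_1(y)$ for $0<y<1$. The function $\Gamma$ is uniformly continuous and vanishes near $\nu$. So the limit is its integral along the segment against $-A\,d\Psi_1$, which has an atom of mass $A/(p-1)$ at $1$.
\end{proof}

\section{Application to the infinite-horizon Lorentz gas}\label{sec:lor}

\subsection{Statement}

We work in the setting of \cite{SV}. A particle moves at unit speed, with elastic reflections, in a $\mathbb Z^2$-periodic array of disjoint convex scatterers. Their boundaries are $C^3$ with non-vanishing curvature. Let $|Q|$ be the free area of one cell. The initial state follows the normalized Liouville measure, and $X_t\in\mathbb R^2$ is the displacement at time $t$.

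A \emph{corridor} is a maximal open strip that meets no scatterer. We assume that there is at least one. We count corridors modulo $\mathbb Z^2$, each with its two orientations. The oriented corridor $i$ has width $d_i$, unit direction $e_i$, and period $l_i$ (the length of the primitive lattice vector parallel to it). For a unit vector $e$, put
\[
A_i=\frac{d_i^2\,l_i}{2\pi|Q|},\qquad A=\sum_iA_i,\qquad D(e)=\sum_iA_i\langle e_i,e\rangle^2 .
\]

\begin{theorem}\label{thm:lor}
Let $e$ be a unit vector with $D(e)>0$, let $v_i=\langle e_i,e\rangle$, and let $\varepsilon,\eta>0$.
\begin{enumerate}
\item Uniformly over the $x\in[\sqrt{t\log t},\,t\max_iv_i]$ such that $|x-v_it|\ge\varepsilon t$ whenever $v_i>0$,
\[
\p(\langle X_t,e\rangle>x)\sim\bPhi\Big(\frac x{\sqrt{D(e)\,t\log t}}\Big)+\frac t{x^2}\sum_{i:\,v_it>x}A_iv_i^2 .
\]
\item Uniformly for $t^{1/2+\eta}\le x\le(1-\varepsilon)t$, we have $\p(|X_t|>x)\sim At/x^2$.
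\item We have $\E\langle X_t,e\rangle^2\sim2D(e)\,t\log t$ and $\E|X_t|^2\sim2A\,t\log t$. For every $m>2$,
\[
\E|X_t|^m\sim\frac m{m-2}\,A\,t^{m-1}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The variance of the limit law of $\langle X_t,e\rangle/\sqrt{t\log t}$ is $D(e)$, so Item 3 proves the doubling effect. For discs of radius $\varrho\in(\sqrt2/4,1/2)$ centered on $\mathbb Z^2$, one finds $D(e)=A/2=(1-2\varrho)^2/(\pi(1-\pi\varrho^2))$.
\end{remark}

\subsection{Verification of the assumptions}

The excursions are the free flights, under the invariant probability of the collision map. The path $\varphi_j$ is the displacement in the direction $e$, and $\E V_0=0$ by time reversal. We use three known facts.

\begin{itemize}
\item[(L1)] (\cite{Bl,SV}.) There are finitely many corridors. A sufficiently long flight crosses one of them from side to side, at an angle $O(1/\tau_0)$, and its parts outside this corridor have bounded length.
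\item[(L2)] (Chernov \cite{Ch}; see also \cite{SV,MPT}.) The collision map is modelled by a mixing Young tower \cite{Y1} with exponential tails. The lattice displacement between the two scatterers joined by a flight is constant on the elements of the tower partition. Two orbits that visit the same elements at times $-m,\dots,m$ are at distance $O(e^{-cm})$ at times $0$ and $1$.
\item[(L3)] (\cite[Lemma 16]{SV}.) For every $K'$ there is $\delta'\in(0,1)$ such that
\[
\p\big(n\le\tau_0<n+1,\ \tau_j>n^{1-\delta'}\text{ for some }1\le j\le K'\log n\big)\ll n^{-3-\delta'}.
\]
\end{itemize}

The type of a long flight is the oriented corridor that it crosses, and short flights are given any type. By (L1), \eqref{straight} holds with the velocities $v_i$, and even with $\varepsilon=0$.

The quantity $\p(\tau_0>y,\iota_0=i)/\bt$ is the rate per unit time of flights of type $i$ longer than $y$. A crossing of the corridor at angle $\alpha$ belongs to a flight of length $d_i/\sin\alpha+O(1)$. The Liouville flux entering through one period of the two sides, at angles less than $\alpha$, is $2l_i(1-\cos\alpha)/(2\pi|Q|)$. Taking $\sin\alpha=d_i/(y+O(1))$, we get
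\begin{equation}\label{flux}
\p(\tau_0>y,\ \iota_0=i)/\bt=A_iy^{-2}+O(y^{-3}).
\end{equation}
So the excursions are ballistic, with $p=2$ and $a=D(e)$.

Let $\xi_j$ be the element of the tower visited at time $j$, the elements being indexed by a level and a return branch. Given the symbols up to time $0$, the time of the next return to the base is known. By bounded distortion, the conditional law at that time has a density on the quotient base whose logarithm is uniformly Lipschitz. Such laws converge to equilibrium in total variation at a uniform exponential rate \cite{Y2}. The waiting time has exponential tails, so $(\xi_j)$ is $\beta$-mixing with exponential rate. By (L2), Lemma \ref{berbee} applies and (H3) holds.

For $j\ge K'\log y$ with $K'$ large, (H3) gives $\p(\tau_0>y,\tau_j>y)\ll y^{-4}$. For smaller $j$, we sum (L3) over $y-1\le n\le y^{1+\delta'}$ and add $\p(\tau_0>y^{1+\delta'})$. This proves (H2).

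\begin{proof}[Proof of Theorem \ref{thm:lor}]
We have $V_0=v_{\iota_0}\tau_0+O(1)$, so \eqref{flux} gives $B_t=D(e)\,t(\log t+O(1))$. Replace $B_t$ by $D(e)\,t\log t$ in $G_t(x)$. If $x^2\le B_t\sqrt{\log t}$, this changes $G_t(x)$ by a factor $1+o(1)$. For larger $x$, both versions are $o(t/x^2)$. Since $\Psi_t(y)=ty^{-2}\I_{y<t}$, Item 1 follows from Theorem \ref{thm:ball}.

Choose an orthonormal basis whose two vectors satisfy $D>0$. By \eqref{closeL} for the two coordinates, $\p\big(\big||X_t|-L_t\big|>\varepsilon'x\big)=o(t/x^2)$ for every $\varepsilon'>0$. With \eqref{lawL}, this gives Item 2.

The second moments are given by Theorem \ref{thm:mom}, as the values of $D$ on the basis add up to $A$. Let $m>2$. By Theorem \ref{thm:ball} for the coordinates, the values $x\le\varepsilon t$ contribute $O((t\log t)^{m/2}+\varepsilon^{m-2}t^{m-1})$ to $\int_0^tmx^{m-1}\p(|X_t|>x)\,dx$. By Item 2, the other values contribute $(1+o(1))At^{m-1}\int_\varepsilon^1my^{m-3}dy$. We let $\varepsilon\to0$.
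\end{proof}

\section{Two deviation bounds}\label{sec:red}

In this section $g=\lceil\log^2t\rceil$. A quantity is \emph{negligible} if it is $O(t^{-k})$ for every $k$, and an event is negligible if its probability is. We write $W^y=\max(-y,\min(W,y))$. The condition $a>0$ is not used here.

We first deal with the size bias. By (H1), for any event $E$,
\begin{equation}\label{holder}
\tp(E)\ll\int_0^\infty\min(\p(E),u^{-p})\,du\ll\p(E)^{1-1/p}.
\end{equation}
So $\p$-negligible events are $\tp$-negligible.

Now apply (H3) to intervals at distance at least $g$, of total length $O(t)$, with $0\in I_1$. Arguing as in \eqref{holder}, we see that $\E|\tau_0-\tau_0^*|$ is negligible. Hence $\tp$ is at negligible total variation distance from $\tau_0^*\p/\bt$. Under the latter probability the starred blocks are still independent, and only the law of the first one is modified. We record the conclusion.

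\begin{itemize}
\item[(D)] Under $\tp$, outside a negligible event and up to negligible errors on the $Z_j$, the blocks can be replaced by independent ones. The block containing $0$ keeps its $\tp$-law, and the others have their $\p$-laws.
\end{itemize}

\begin{lemma}\label{lem:trunc}
Let $W_j=V_j$ or $W_j=\tau_j-\bt$, let $\varepsilon>0$, and let $j_1<\dots<j_n$. Assume that $n$ and $y$ are $O(t)$ and that $1\le n\le y^q$. Then the event $\max_{k\le n}|\sum_{i\le k}W_{j_i}^y|>t^\varepsilon y$ is negligible. Consequently, if $u=O(t)$ and $1\le n\le(ut^{-\varepsilon})^q$, then up to a negligible term
\begin{equation}\label{crude}
\p\Big(\max_{k\le n}\Big|\sum_{i\le k}W_{j_i}\Big|>u\Big)\ll n\,t^{p\varepsilon}u^{-p}.
\end{equation}
\end{lemma}

\begin{proof}
By (H1), $n|\E W_0^y|\ll ny^{1-q}\le y$ and $n\E(W_0^y)^2\ll y^2\log t$. Split the indices into $g$ classes according to their residue modulo $g$. Within a class, (H3) replaces the variables by independent ones, since truncation is a Lipschitz operation. By Bernstein's maximal inequality, the centered partial sums of a class exceed $t^\varepsilon y/(2g)$ with probability $O(\exp(-t^{\varepsilon/2}))$. This proves the first claim. For the second, take $y=ut^{-\varepsilon}$ and add $n\p(|W_0|>y)$.
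\end{proof}

Our first bound shows that, far from the scale of the limit law, only one excursion matters.

\begin{proposition}\label{prop:one}
Let $\eta>0$. There is $\varkappa>0$ such that the following holds uniformly for $t^{1/q+\eta}\le x\le Kt$. Put $y=xt^{-\varkappa}$ and $n=\lceil t/\tau_*\rceil+1$, and call $\omega_j$ \emph{long} if $M_j>y$. Then
\begin{equation}\label{pairs}
\sum_{0\le i<j\le n}\tp(M_i>y,\ M_j>y)=o(tx^{-p}).
\end{equation}
Moreover, outside an event of $\tp$-probability $o(tx^{-p})$, at most one long excursion meets the window, and the total contribution of the other excursions to $S_s$ is at most $2xt^{-\varkappa/2}$ in absolute value, for all $s\le t$.
\end{proposition}

\begin{proof}
Take $\varkappa\le\eta/2$, so that $y\ge t^{1/q+\eta/2}$. We distinguish four kinds of pairs. Negligible terms are omitted.
\begin{enumerate}
\item If $j<2g$, then \eqref{holder} and (H2) bound the term by $Cy^{-(p+\delta)(1-1/p)}$.
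\item If $i<g$ and $j\ge2g$, use (D) for $[0,i]$ and $\{j\}$, and then \eqref{holder}. The term is $O(y^{1-p}y^{-p})$.
\item If $i\ge g$ and $j-i<g$, use (D) for $\{0\}$ and $[i,j]$, and then (H2). The term is $O(y^{-p-\delta})$.
\item If $i\ge g$ and $j-i\ge g$, use (D) for $\{0\}$, $\{i\}$ and $\{j\}$. The term is $O(y^{-2p})$.
\end{enumerate}
The numbers of such pairs are $O(g^2)$, $O(gt)$, $O(gt)$ and $O(t^2)$. Since $y\le Kt$, the sum in \eqref{pairs} is at most a constant times
\[
tx^{-p}\cdot t^{p\varkappa}\big(g^2y^{-\delta(1-1/p)}+gy^{1-p}+gy^{-\delta}+ty^{-p}\big).
\]
We have $y\ge t^{1/2}$ and $ty^{-p}\le t^{-p\eta/2}$. So \eqref{pairs} holds when $\varkappa$ is small enough.

Only $\omega_0,\dots,\omega_n$ can meet the window. By \eqref{pairs}, we may assume that at most one of them is long. The contribution of the others to $S_s$ then differs from some partial sum $V_1^y+\dots+V_k^y$, $k\le n$, by at most $3y$. Indeed there are at most two incomplete excursions, and at most one long term to remove. For large $t$ we have $n\le y^q$. By Lemma \ref{lem:trunc} and \eqref{holder}, these partial sums are bounded by $t^{\varkappa/2}y$ outside a $\tp$-negligible event.
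\end{proof}

Our second bound shows that, near the scale of the limit law, $S_t$ is a sum of independent blocks. Fix $\rho>0$ such that
\begin{equation}\label{rho}
2\rho<1-1/q,\qquad(2p+9)\rho<\delta/3,\qquad\text{and}\quad6p\rho\le2-p\ \text{ if }p<2 .
\end{equation}
Put
\[
\eta_0=\frac\rho{4p},\qquad b=\lceil t^\rho\rceil,\qquad n=\lfloor t/\bt\rfloor,\qquad N=\Big\lfloor\frac n{b+g}\Big\rfloor,\qquad u=t^{1/q-\eta_0}.
\]
Note that $Nb\bt=t(1+O(g/b))$. Let $U,U_1,\dots,U_N$ be i.i.d., with the $\p$-law of $V_1+\dots+V_b$, and let $\Sigma=U_1+\dots+U_N$.

\begin{proposition}\label{prop:blocks}
There is $r_t=o(t^{1-p/q-p\eta_0})$ such that, for all real $x$,
\[
\p(\Sigma>x+6u)-r_t\le\tp(S_t>x)\le\p(\Sigma>x-6u)+r_t .
\]
\end{proposition}

\begin{proof}
Let $I_k=[k(b+g)-b,\,k(b+g)-1]$ for $1\le k\le N$, and let $I'$ be the rest of $[g,n-1]$. Put $n_1=\lceil t^{1-\rho}\rceil$, so that $|I'|\ll gn_1$. Consider the conditions
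\begin{gather}
\max_{0\le j<g}M_j\le u/g,\label{c1}\\
\max_{g\le k\le n+n_1}\Big|\sum_{j=g}^{k}(\tau_j-\bt)\Big|\le\bt n_1/2,\label{c2}\\
\max_{|j-n|\le n_1}M_j\le u,\qquad\max_{|k-n|\le n_1}\Big|\sum_{j=n-n_1}^kV_j\Big|\le u,\qquad\Big|\sum_{j\in I'}V_j\Big|\le u .\label{c3}
\end{gather}
By \eqref{holder}, \eqref{c1} fails with $\tp$-probability $O(g^pu^{1-p})$.

The other conditions involve only indices in $[g,n+n_1]$. By (D), we may estimate their probabilities under $\p$, with halved thresholds. We use \eqref{crude} with $\varepsilon=\eta_0$, which is allowed because $1-\rho-\eta_0>1/q$ and $\rho>2q\eta_0$. We find that \eqref{c2} fails with probability $O(t^{1+p\eta_0}n_1^{-p})$, and \eqref{c3} with probability $O(gn_1t^{p\eta_0}u^{-p})$.

Divided by $t^{1-p/q-p\eta_0}$, these three bounds are respectively of order
\[
g^p\,t^{1/q-1+(2p-1)\eta_0},\qquad t^{p(1/q-1+\rho+2\eta_0)},\qquad g\,t^{-p\eta_0}.
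\]
By \eqref{rho}, they all tend to $0$.

Suppose now that \eqref{c1}--\eqref{c3} hold. Since $u=o(n_1)$, for large $t$ we have
\[
T_{n-n_1}\le\zeta\tau_0+t<T_{n+n_1}.
\]
So the window ends in an excursion whose index is within $n_1$ of $n$. We compare $S_t$ with $\sum_k\sum_{j\in I_k}V_j$. The first $g$ excursions cost at most $u$, and so does the last, incomplete one. Changing the last index to $n-1$ costs at most $2u$, and removing $I'$ costs at most $u$. The total is at most $5u$. It remains to apply (D) to $\{0\},I_1,\dots,I_N$.
\end{proof}

\section{Proofs of the results of Section \ref{sec:main}}\label{sec:proofs}

\subsection{Preparatory material}\label{sec:prep}

\begin{lemma}\label{lem:cov}
If $p\ge2$, then $|\Cov(V_0^h,V_k^h)|\ll e^{-ck}$, uniformly for $k\ge1$ and $1\le h<\infty$. If $p>2$, then $\Var(V_1+\dots+V_n)=n\bt\sigma^2+O(1)$.
\end{lemma}

\begin{proof}
Write $V^h=\sum_{i\ge0}D_i(V)$, where $D_0(V)=V^1$ and $D_i(V)=V^{\min(h,2^i)}-V^{\min(h,2^{i-1})}$ for $i\ge1$. Each $D_i$ is $1$-Lipschitz and bounded by $2^i$. For $i\ge1$, $D_i(V_j)$ vanishes unless $M_j>2^{i-1}$.

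Let $i\ge l$. By (H1) and (H2), the covariance of $D_i(V_0)$ and $D_l(V_k)$ is at most, in absolute value,
\[
C\,2^{i+l}\min\big(2^{-2i},2^{-(2+\delta)l}\big)\le C\,2^{-i\delta/(2+\delta)} .
\]
The last step is a geometric mean with weights $(1+\delta)/(2+\delta)$ and $1/(2+\delta)$. By (H3), the same covariance is $O(4^ie^{-ck})$. Both bounds remain true when $V_0$ and $V_k$ are exchanged. Summing the smaller bound over $i\ge l\ge0$ gives the first claim. For $p>2$, let $h\to\infty$ and sum the covariances.
\end{proof}

\begin{lemma}
If $p>2$ and $a>0$, then $\sigma>0$.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{lem:cov}, the sums of the $V_j$ over intervals are bounded in $\mathbb L^2$. For large $y$, put $n=\lceil y^p\rceil$ and $g=\lceil\log^2y\rceil$. The events $E_j=\{|V_j|>5y\}$, $1\le j\le n$, have probability of exact order $1/n$.

Let $E_j'$ be the part of $E_j$ on which $M_i\le y/g$ for $0<|i-j|<g$, and on which the sums of the $V_i$ over $[1,j-g]$ and over $[j+g,n]$ are both at most $y$ in absolute value. By (H2), (H3) and Chebyshev's inequality,
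\[
\p(E_j\setminus E_j')\ll g(y/g)^{-p-\delta}+y^{-p-2}=o(1/n).
\]
By (H2) and (H3) again, $\E(\sum_j\I_{E_j})^2\ll1+ngy^{-p-\delta}+n^2y^{-2p}\ll1$. The Cauchy--Schwarz inequality gives $\p(\bigcup_jE_j')\ge c$. But $|V_1+\dots+V_n|>y$ on this union, which contradicts the $\mathbb L^2$ bound as $y\to\infty$.
\end{proof}

We now study the block variable $U$. Let $x\le2t^{1/q+\eta_0}$, with $x\ge-\sqrt{B_t}$ if $p\ge2$ and $x\ge w_tt^{1/p}/2$ if $p<2$. Put
\begin{equation}\label{ell}
\ell=\log(\bx^p/t),\qquad h=\bx/\ell^4,\qquad\bar U=U\I_{|U|\le h}.
\end{equation}
Thus $e^{-\ell}=t\bx^{-p}$. Uniformly in $x$ we have $\ell\to\infty$, $\ell\ll\log t$, and $h\ge t^{1/3}$ for large $t$.

\begin{lemma}\label{lem:U}
Uniformly for $y\ge t^{1/3}$,
\begin{equation}\label{tailU}
N\p(\pm U>y)=(a_\pm+o(1))\,ty^{-p}.
\end{equation}
Uniformly for $x$ as above,
\begin{equation}\label{varU}
N\E\bar U=O(\bx e^{-c\ell}),\qquad N\Var\bar U=B_t+O(\bx^2e^{-c\ell}).
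\end{equation}
\end{lemma}

\begin{proof}
Take $U=V_1+\dots+V_b$. The terms with $M_j\le y/b^2$ add up to at most $y/b$ in absolute value. By (H2) and \eqref{rho}, the expected number of pairs of terms with $M_j>y/b^2$ is
\[
O\big(b^2(y/b^2)^{-p-\delta}\big)=O\big(by^{-p}\cdot b^{1+2p+2\delta}y^{-\delta}\big)=o(by^{-p}).
\]
So, up to $o(by^{-p})$, the probability $\p(\pm U>y)$ lies between $b\p(\pm V_0>y+y/b)$ and $b\p(\pm V_0>y-y/b)$. This gives \eqref{tailU}.

Since $U$ is centered, it follows that $N|\E\bar U|\ll th^{1-p}=\bx e^{-\ell}\ell^{4(p-1)}$. For the variance we distinguish three cases.

\smallskip
\emph{The case $p<2$.} We use \eqref{tailU} for $y\ge t^{1/3}$, and $\p(|U|>y)\ll b^{1+p}y^{-p}$ for smaller $y$. Here $h\ge t^{1/2}$, so \eqref{rho} gives
\[
N\E\bar U^2\ll tb^pt^{(2-p)/3}+th^{2-p}\ll th^{2-p}\le\bx^2e^{-\ell}.
\]

\emph{The case $p>2$.} By Lemma \ref{lem:cov}, $N\Var U=\sigma^2t+O(tg/b)$. By \eqref{tailU}, $N\E U^2\I_{|U|>h}\ll th^{2-p}$. The total error is $O(t^{1-c})$. This is of the required form, because $\bx^2\ge\sigma^2t$ and $\ell\ll\log t$.

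\smallskip
\emph{The case $p=2$.} Let $U'=V_1^h+\dots+V_b^h$. We always have $|\bar U-U'|\le(b+1)h$. If at most one $M_j$ exceeds $h/b^2$, then $|\bar U-U'|\le3h$. If in addition all the $|V_j|$ are at most $h/2$, then $\bar U=U'$. Hence, by (H1), (H2) and \eqref{rho},
\[
\E(\bar U-U')^2\ll h^2\cdot bh^{-2}+b^2h^2\cdot b^2(h/b^2)^{-2-\delta}\ll b .
\]
By Lemma \ref{lem:cov}, $\Var U'=b\,(\E\min(V_0^2,h^2)+O(1))$. By (H1), replacing $h^2$ by $t$ changes this expectation by $O(|\log(h^2/t)|)=O(\ell)$. So $N\Var U'=B_t+O(t\ell)$, which is $O(\bx^2)$. Comparing standard deviations, we get
\[
N\Var\bar U=B_t+O(t\ell+\sqrt t\,\bx)=B_t+O(\bx^2e^{-\ell/2}).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}}

\noindent\emph{Proof of Item 1.} We first show that, uniformly for $x$ as in Lemma \ref{lem:U},
\begin{equation}\label{iid}
\p(\Sigma>x)=(1+o(1))\,G_t(x)+(a_++o(1))\,e^{-\ell}.
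\end{equation}
Let $\bar\Sigma=\bar U_1+\dots+\bar U_N$ and $\bar\Sigma'=\bar\Sigma-\bar U_1$. The estimates \eqref{varU} hold with $N-1$ in place of $N$, so what we prove for $\bar\Sigma$ also holds for $\bar\Sigma'$. Put $z=\bx/\sqrt{B_t}\in[1,\infty]$. For fixed $\varepsilon>0$, Bernstein's inequality and \eqref{varU} give
\begin{equation}\label{bern}
\p(|\bar\Sigma|>\varepsilon\bx)\le2\exp\big(-c_\varepsilon\min(z^2,\ell^4)\big).
\end{equation}

We also need Cram\'er's theorem in the form given by Feller \cite{Fe}. For a sum of independent centered variables, with total variance $s^2$ and with terms bounded by $\lambda s$, the probability of exceeding $ws$ is $(1+o(1))\bPhi(w)$, uniformly as $\lambda(1+|w|)^3\to0$.

If $z\le\ell^{3/4}$, this applies to $\bar\Sigma$ at the level $x$, since $z^3h/\sqrt{B_t}=z^4/\ell^4\le1/\ell$. By \eqref{varU}, the standardized level differs from $x/\sqrt{B_t}$ by $O(z^3e^{-c\ell})=o(1/z)$. Hence $\p(\bar\Sigma>x)\sim G_t(x)$. If $z>\ell^{3/4}$, then $x=\bx$, and by \eqref{bern} both $\p(\bar\Sigma>x)$ and $G_t(x)$ are $o(e^{-\ell})$. In all cases,
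\begin{equation}\label{gauss}
\p(\bar\Sigma>x)=(1+o(1))\,G_t(x)+o(e^{-\ell}).
\end{equation}

By \eqref{tailU}, $\pi:=N\p(|U|>h)\ll\ell^{4p}e^{-\ell}$, so that $\pi^2=o(e^{-\ell})$. Decomposing according to the number of indices $k$ with $|U_k|>h$, we get
\begin{equation}\label{dec}
\p(\Sigma>x)=\p(\bar\Sigma>x)+O\big(\pi\,\p(\bar\Sigma'>x)\big)+N\p\big(|U_1|>h,\ U_1+\bar\Sigma'>x\big)+O(\pi^2).
\end{equation}
The first two terms are handled by \eqref{gauss}. It remains to treat the third one.

If $z\le\ell^{1/4}$, then $G_t(x)\ge\bPhi(\ell^{1/4})$. So $\pi$ and $e^{-\ell}$ are both $o(G_t(x))$, and \eqref{iid} follows.

If $z>\ell^{1/4}$, then $x=\bx$, and \eqref{bern} gives $\pi\,\p(|\bar\Sigma'|>\varepsilon x)=o(e^{-\ell})$. Up to $o(e^{-\ell})$, the third term of \eqref{dec} then lies between $N\p(U>(1+\varepsilon)x)$ and $N\p(U>(1-\varepsilon)x)$. We use \eqref{tailU} and let $\varepsilon\to0$. This completes the proof of \eqref{iid}.

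Now let $x\le t^{1/q+\eta_0}$ be admissible. The error $r_t$ of Proposition \ref{prop:blocks} is $o(t\bx^{-p})$. Replacing $x$ by $x\pm6u$ changes $t\bx^{-p}$ by a factor $1+o(1)$. The same is true of $G_t(x)$ when $x\le\sqrt{B_t}\log t$, because $u/\sqrt{B_t}\ll t^{-\eta_0}$. For larger $x$, the Gaussian terms are negligible. So Item 1 follows from \eqref{iid} and Proposition \ref{prop:blocks}.

\medskip
\noindent\emph{Proof of Item 2.} We use Proposition \ref{prop:one}. Outside its exceptional event, $S_t>x$ implies that $\Delta_j>(1-\varepsilon)x$ for some $j$. This is the upper bound.

Conversely, an excursion with $\Delta_j>(1+\varepsilon)x$ is long. The events
\[
\{\Delta_j>(1+\varepsilon)x\text{ and no other long excursion meets the window}\}
\]
are disjoint. By \eqref{pairs}, their probabilities add up to $\lambda_t((1+\varepsilon)x)-o(tx^{-p})$. Outside the exceptional event, each of them implies $S_t>x$. \qed

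\subsection{Proof of Theorem \ref{thm:ball}}

We begin with Item 2. Let $x<t$. An interval $[s,s+\tau]$ overlaps $[0,t]$ by more than $x$ exactly when $\tau>x$ and $x-\tau<s<t-x$. By \eqref{campbell}, the expected number of excursions of type $i$ with overlap larger than $x$ is therefore
\[
\frac1{\bt}\,\E\big[(t+\tau_0-2x)\I_{\tau_0>x,\ \iota_0=i}\big]
=A_i\Big(\frac{t-2x}{x^p}+\frac p{p-1}\,\frac1{x^{p-1}}\Big)+o(tx^{-p})=A_i\Psi_t(x)+o(tx^{-p}).
\]
For $x\ge t$ this number is zero. These excursions are long, so \eqref{pairs} gives \eqref{lawL}. The computation also shows that $\tp(L_t>K'x)\ll K'^{-p}tx^{-p}$ for $K'\ge1$.

Suppose that $L_t\le K'x$ and that we are outside the exceptional event of Proposition \ref{prop:one}. Either the long excursion achieves $L_t$, or all the overlaps are at most $xt^{-\varkappa}$. In both cases, \eqref{straight} bounds the quantity in \eqref{closeL} by $2\varepsilon'K'x+2C_{\varepsilon'}+o(x)$, for any $\varepsilon'>0$. Choosing $K'$ large and then $\varepsilon'$ small gives \eqref{closeL}.

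We turn to Item 1. For $x\le t^{1/q+\eta_0}$ we have $\bx=o(t)$, so $\Lambda_t(\bx)=(a_++o(1))t\bx^{-p}$, and Theorem \ref{thm:gen} applies. For larger $x$ the Gaussian term is negligible. By \eqref{lawL} and \eqref{closeL}, for any $\varepsilon'\in(0,1)$,
\[
\Lambda_t((1+\varepsilon')x)-o(tx^{-p})\le\tp(S_t>x)\le\Lambda_t((1-\varepsilon')x)+o(tx^{-p}).
\]
Since $x/t$ stays away from the positive $v_i$, we have $\Lambda_t((1\pm\varepsilon')x)=\Lambda_t(x)+O(\varepsilon'tx^{-p})$ for small $\varepsilon'$. We let $\varepsilon'\to0$. \qed

\subsection{Proof of Theorem \ref{thm:mom}}

By \eqref{straight} and $\tau_j\ge\tau_*$, there is $K\ge\max_i|v_i|$ such that $|S_t|\le Kt$ for $t\ge1$. Put $x_t=\sqrt{B_t}$ if $p\ge2$, and $x_t=t^{1/p}\log\log t$ if $p<2$.

We integrate Item 1 of Theorem \ref{thm:ball}, for $S_t$ and for $-S_t$, against $mx^{m-1}dx$. By monotonicity of the tail, the excluded neighborhoods of the points $|v_i|t$ contribute $O(\varepsilon t^{m+1-p})$. Letting $\varepsilon\to0$, we obtain
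\begin{multline}\label{mom}
\tE|S_t|^m=(1+o(1))B_t^{m/2}\,\E|\mathcal N|^m+\sum_{i:\,v_i\ne0}A_i\int_{x_t}^{Kt}mx^{m-1}\Psi_t(x/|v_i|)\,dx\\
+o\Big(t^{m+1-p}+t\int_{x_t}^{Kt}x^{m-1-p}dx\Big)+O(x_t^m)\I_{p<2}.
\end{multline}
For $p\ge2$ we have used that the polynomial term contributes $O(tx_t^{m-p})=o(B_t^{m/2})$ on $[0,x_t]$.

Suppose that $m>p$. The $i$th integral in \eqref{mom} is equivalent to $|v_i|^mt^{m+1-p}$ times
\[
\int_0^1my^{m-1}\Psi_1(y)\,dy=\frac m{m-p}+\frac{2-p}{p-1}\,\frac m{m+1-p}=\frac{m(m-1)}{(p-1)(m-p)(m+1-p)} .
\]
If $p<2$, we also have $x_t^m=o(t^{m+1-p})$, because $m/p<m+1-p$. This proves Item 1.

In the cases of Item 2, all the terms of \eqref{mom} after the first one are $o(B_t^{m/2})$.

Finally, let $m=p\le2$. The sum in \eqref{mom} is equivalent to $p\,a\,t\log(t/x_t)\sim(p-1)\,a\,t\log t$, and the error terms are $o(t\log t)$. The Gaussian term vanishes if $p<2$, and is equivalent to $a\,t\log t$ if $p=2$. This proves Item 3. \qed

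\end{document}
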